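\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}
\newcommand{\ex}{\mathfrak t}
\newcommand{\Zb}{\bar Z_\tau}
\newcommand{\II}{\mathrm{II}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Rre}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Brownian motion and local regularity]{Brownian Motion and Local
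Regularity of the $\dbar$-Neumann Problem in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\C^2$ be a smooth, bounded, pseudoconvex domain with Levi form
$\lam$. Suppose that Brownian motion in the complex tangential directions has
probability $O(\delta^\infty)$ of covering any fixed distance inside
$\{\lam<\delta\}$. We prove that the $\dbar$-Neumann operator and the Bergman and
Szeg\H o projections are then locally regular. No superlogarithmic estimate is needed.
On Hartogs domains, we show that the planar form of this condition describes exactly
the lower bounds on the Levi form which force regularity of the Bergman projection
over open subsets of the base. We also show that an Aharonov-Bohm effect prevents
this regularity from being characterized by the size of the Levi form.
\end{abstract}

\keywords{$\bar\partial$-Neumann problem, hypoellipticity, infinite type, Hartogs
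domain, Feynman-Kac-It\^o formula, Aharonov-Bohm effect}
\subjclass[2020]{32W05 (Primary), 32W10, 35H10, 60H30}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}

Let $\Omega\subset\C^2$ be a smooth, bounded, pseudoconvex domain with boundary $M$.
Let $J$ be the complex structure, $H=TM\cap JTM$ the complex tangent bundle, and
$\lam\geq0$ the Levi form. By a \emph{horizontal Brownian motion} we mean a diffusion
$\omega_s$ on $M$ with generator
\begin{equation}\label{eq:L}
\LL=X_1^2+X_2^2+Y,
\end{equation}
where $X_1$ and $Y$ are smooth sections of $H$, $X_1$ has no zeros, and $X_2=JX_1$.
Let $\ex_r$ be the first time that $|\omega_s-\omega_0|=r$. We say that $\lam$ is
\emph{confining} on an open set $U\subset M$ if there is a horizontal Brownian motion
so that, for each compact $K\subset U$, each small $r>0$ and each $n$,
\begin{equation}\label{eq:confining}
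\sup_{x\in K}\PP_x\big\{\lam(\omega_s)<\delta\text{ for all }s\leq\ex_r\big\}
=O(\delta^n)\qquad\text{as }\delta\to0.
\end{equation}
An operator $R$ on $L^2$ is \emph{locally regular in $U$} if $Rf$ is smooth up to $U$
whenever $f$ is. The problem we study is to determine how $\lam$ may degenerate
without destroying local regularity. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\Omega\subset\C^2$ be a smooth, bounded, pseudoconvex domain whose Levi form is
confining on $U$. Then the $\dbar$-Neumann operator $N$ on $(0,1)$-forms, the Bergman
projection $\BB$ and the Szeg\H o projection are locally regular in every open subset
of $U$.
\end{thm}

The theorem assumes no symmetry of $\Omega$ and no structure of the set of points of
infinite type. We first recall what is known at such points, and then explain in
what sense \eqref{eq:confining} is optimal.

\subsection{Local regularity at points of infinite type}
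At points of finite type, local regularity follows from a subelliptic estimate
\cite{Ko72,Ca87}, while an analytic disc in the boundary rules it out
\cite{Ca81,DP81}. Between these extremes no characterization is known. Kohn
\cite{Ko02} proves that a superlogarithmic estimate is sufficient, and Christ
\cite{Ch02} proves that such an estimate is also necessary for $\dbar_b$ on
three-dimensional tubes. It is not necessary in general. Kohn \cite{Ko00}, Baracco,
Khanh and Zampieri \cite{BKZ14}, and Baracco, Pinton and Zampieri \cite{BPZ15} obtain
local regularity when the derivatives of suitable cutoff functions are controlled by
multipliers, and Christ \cite{Ch01a} has a general criterion of this kind for sums of
squares. In the other direction, Christ \cite{Ch01b} shows that hypoellipticity can
fail when $\lam$ vanishes only on a curve transverse to $H$. In \cite{Ch00} he
proposes that hypoellipticity should be governed by a geometry attached to the operator.

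For real operators, probabilistic criteria go back to Kusuoka and Stroock \cite{KS85}
and Bell and Mohammed \cite{BM95}, who use the Malliavin calculus. Condition
\eqref{eq:confining} is in their spirit, but it refers to the distance covered by the
path and not to the time elapsed. In Appendix \ref{sec:compare} we give a domain to
which Theorem \ref{thm:main} applies although the superlogarithmic estimate fails near
every point of a surface in $M$, even with a multiplier.

\subsection{Hartogs domains and magnetic Schr\"odinger operators}
Let $D\subset\C$ be a bounded domain and $\phi\in C^\infty(D)$ a subharmonic function.
We always assume that
\[
\Omega_\phi=\{(z,w):z\in D,\ |w|<e^{-\phi(z)}\}
\]
is bounded and has smooth boundary. If $\psi\in C^\infty(\C)$ is subharmonic, then
$\Omega_{\phi+\psi}$ is another such domain, since it is the image of $\Omega_\phi$
under $(z,w)\mapsto(z,e^{-\psi}w)$. Over compact subsets of $D$, the Levi form is
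comparable to $B=\triangle\phi$.

We call $B$ \emph{confining} if \eqref{eq:confining} holds on $D$, with $B$ in place of
$\lam$ and with planar Brownian motion. The probability in \eqref{eq:confining} is
then an ordinary harmonic measure in the open set $\{B<\delta\}$. We say that an
operator is \emph{regular over the base} if it is locally regular in
$\{(z,w)\in M:z\in W\}$ for every open $W\subset D$.

\begin{thm}\label{thm:sharp}
The following are equivalent:
\begin{enumerate}
\item[(a)] $\triangle\phi$ is confining;
\item[(b)] for every subharmonic $\psi\in C^\infty(\C)$, the Bergman projection of
$\Omega_{\phi+\psi}$ is regular over the base.
\end{enumerate}
If (a) fails, there are subharmonic $\psi$, arbitrarily small in
$C^\infty(\overline D)$, so that neither $\BB$ nor $N$ is regular over the base on
$\Omega_{\phi+\psi}$. If $\triangle\phi\geq c\exp(-|\Imm z|^{-\alpha})$ for some
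$c,\alpha>0$, then (a) and (b) are also equivalent to:
\begin{enumerate}
\item[(c)] for every subharmonic $\psi\in C^\infty(\C)$, the operator $N$ of
$\Omega_{\phi+\psi}$ is locally regular in every open subset of the boundary lying
over $D$.
\end{enumerate}
\end{thm}

A Fourier series in $\arg w$ turns $\dbar$ on $\Omega_\phi$ into a family of
Schr\"odinger operators $\Box_\tau$ with magnetic field $\tau B$ and electric
potential $\tau B$. Berndtsson \cite{Be96} estimates such operators by means of Kato's
inequality, and Raich \cite{Ra06} bounds their heat kernels with the
Feynman-Kac-It\^o formula. Both methods discard the magnetic phase. Building on Fu and
Straube \cite{FS02}, Christ and Fu \cite{CF05} prove that nothing is lost in this way
if the question is compactness: on smooth Hartogs domains, $N$ is compact exactly when
property $(P)$ holds. They show that the Aharonov-Bohm effect does matter for
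nonsmooth weights. For regularity, it matters even in the smooth case.

\begin{thm}\label{thm:AB}
For every $\ep>0$ there are domains $\Omega_{\phi_0}$ and $\Omega_{\phi_1}$ over the
same disc with
\[
\triangle\phi_0\leq\triangle\phi_1\leq(1+\ep)\triangle\phi_0,
\]
so that $\BB$ is regular over the base on $\Omega_{\phi_1}$ but not on
$\Omega_{\phi_0}$.
\end{thm}

\subsection{Discussion of the theorems}
Theorems \ref{thm:sharp} and \ref{thm:AB} settle the role of the size of the Levi form
for regularity over the base. The lower bounds which imply it are exactly the
confining ones, and no condition that is invariant under passing to a comparable Levi
form can be both necessary and sufficient. We do not obtain a necessary condition on
general domains, and we do not claim that every superlogarithmic estimate implies
\eqref{eq:confining}.

The proof of Theorem \ref{thm:main} has three steps. In Section \ref{sec:weights}, we
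build a weight from the semigroup generated by $\LL-\sigma\lam$, where $\sigma$ is a
large parameter. In Section \ref{sec:hypo}, we put this weight in an energy identity
in place of a cutoff function. Only the sign of $\LL$ applied to the weight enters the
main term. All other derivatives of the weight cost a fixed power of $\sigma$ and come
with a gain of half a derivative. Taking $\sigma$ to be a small power of the frequency
improves the regularity of a solution by a fixed amount. In Section \ref{sec:main}, we
reduce the $\dbar$-Neumann problem to the boundary, following Chang, Nagel and Stein
\cite{CNS92}.

Theorems \ref{thm:sharp} and \ref{thm:AB} require a lower bound for an oscillatory
path integral. As in \cite{CF05}, we remove the phase by making fluxes integral. We
then use a pigeonhole argument to place a steep wall where few paths can touch it.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
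\section{Notation and Definitions}\label{sec:notation}

A quantity is \emph{negligible} if it is $O(\delta^n)$, $O(\sigma^{-n})$ or
$O(\tau^{-n})$ for every $n$, according to the parameter in use.

\subsection{Notation for operators on $M$}
Let $\nu$ be the outer unit normal, $T=J\nu$, and $\II$ the second fundamental form,
taken positive on the sphere. The bundle $H$ is trivial. Set $e_j=X_j/|X_1|$. Then
\begin{equation}\label{eq:levi}
\lam=\II(e_1,e_1)+\II(e_2,e_2),\qquad [e_1,e_2]\equiv-\lam T\pmod H,
\qquad \dv_MT=0.
\end{equation}
Let $\Lambda=(1-\triangle_M)^{1/2}$, $\|v\|_s=\|\Lambda^sv\|$ and
\[
\tn v_s^2=\|v\|_s^2+\|X_1v\|_s^2+\|X_2v\|_s^2.
\]
We write $\Psi^m$ for the pseudodifferential operators of order $m$ and type $(1,0)$.
The symbol of $-iT$ is $\xi(T)$, and we set
\[
\Sigma^\pm=\{\xi\in T^*M:\xi|_H=0,\ \pm\xi(T)>0\}.
\]
A classical operator of order one whose principal symbol vanishes on
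$\Sigma^+\cup\Sigma^-$ has the form $A_1X_1+A_2X_2+A_0$ with $A_j\in\Psi^0$.

\begin{defn}
An operator is \emph{admissible} if it has the form
\[
P=-X_1^2-X_2^2+\mu\Lambda+A_1X_1+A_2X_2+A_0,
\]
where $\mu\geq0$ is smooth and $A_j\in\Psi^0$. A family of admissible operators is
\emph{bounded} if $\mu$ is fixed and the $A_j$ stay in a bounded subset of $\Psi^0$.
\end{defn}

\subsection{Facts about diffusions}
Planar Brownian motion will have generator $\triangle$. For this process and for
horizontal Brownian motion, if $r$ is small then
\begin{equation}\label{eq:exit}
\PP_x\{\ex_r\leq s\}\leq Ce^{-cr^2/s}\qquad\text{and}\qquad
\PP_x\{\ex_r>s\}\leq Ce^{-cs/r^2},
\end{equation}
uniformly in $x$. The first bound is the exponential martingale inequality. For the
second, let $f(y)=\langle y-x,X_1(x)\rangle$. Since $\LL f^2\geq c$ near $x$, the mean
exit time from the ball is $O(r^2)$ from any starting point in it, and the Markov
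property gives the claim.

We also use that the stochastic flow $x\mapsto\omega_s$ is smooth, and that every
moment of every derivative in $x$ grows at most exponentially in $s$, uniformly in $x$
\cite[Chapter 4]{Ku90}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Weights From the Feynman-Kac Semigroup}\label{sec:weights}

\begin{lem}\label{lem:kill}
If $\lam$ is confining on $U$, $K\subset U$ is compact and $r>0$ is small, then
\[
\sup_{x\in K}\EE_x\exp\Big(-\sigma\int_0^{\ex_r}\lam(\omega_s)\,ds\Big)
\]
is negligible. The same holds in the plane with $B$ in place of $\lam$.
\end{lem}

\begin{proof}
Let $\delta=\sigma^{-1/5}$. Outside an event of negligible probability, the path
reaches $\{\lam\geq\delta\}$ by time $\ex_{r/2}$. We have $\lam\geq\delta/2$ within
distance $c\delta$ of the first such point. By \eqref{eq:exit} and the strong Markov
property, the path stays that close for time $\delta^3$, except with probability
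$Ce^{-c/\delta}$. For the remaining paths
$\sigma\int_0^{\ex_r}\lam\,ds\geq\sigma\delta^4/2=\sigma^{1/5}/2$.
\end{proof}

It is essential in the next result that $\beta$ does not depend on $\kappa$.

\begin{prop}\label{prop:weight}
Let $\lam$ be confining on $U$. For each $k$ there is $\beta=\beta(k,\LL)>0$ with the
following property. Let $\kappa\geq1$, and let $\zeta,\chi\in C_c^\infty(U)$ be real
with $\chi=1$ near $\supp\zeta$. Then for all large $\sigma$ there is a real
$a\in C^\infty(M)$, supported in $\supp\chi$, so that $\|a\|_{C^k}\leq C\sigma^\beta$
and
\begin{equation}\label{eq:weight}
-\LL(a^2)-\kappa a^2\geq\zeta^2-\sigma\lam a^2-C\sigma^{-1}.
\end{equation}
The constant $C$ is independent of $\sigma$.
\end{prop}

\begin{proof}
Set
\[
h_s(x)=\EE_x\Big[\exp\Big(-\sigma\int_0^s\lam(\omega_t)\,dt\Big)
\zeta(\omega_s)^2\Big].
\]
Differentiation under the expectation gives $\|h_s\|_{C^j}\leq C\sigma^je^{c_js}$,
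where $c_j$ depends only on $j$ and $\LL$. Also, $\p_sh_s=(\LL-\sigma\lam)h_s$. Let
\[
S=\kappa^{-1}\log\sigma\qquad\text{and}\qquad g=\int_0^Se^{\kappa s}h_s\,ds.
\]
Then $g\geq0$, $\|g\|_{C^j}\leq C\sigma^{j+c_j+2}$ and
\begin{equation}\label{eq:g}
(-\LL+\sigma\lam-\kappa)g=\zeta^2-\sigma h_S.
\end{equation}

Let $x\in\supp\chi$. Separating the cases $\ex_r>S$ and $\ex_r\leq S$, we see from
\eqref{eq:exit} and Lemma \ref{lem:kill} that $h_S(x)$ is at most
$C\sigma^{-c/(\kappa r^2)}$ plus a negligible term. Since $r$ is arbitrary, $h_S$ is
negligible on $\supp\chi$.

A path from $\supp d\chi$ must cover a fixed distance to reach $\supp\zeta$. Thus
Lemma \ref{lem:kill} shows that $g$ is negligible on $\supp d\chi$. So is $dg$, because
a nonnegative function satisfies $|dg|^2\leq C\|g\|_{C^2}\,g$.

Now let $a=\chi(g+\sigma^{-1})^{1/2}$. The $C^k$ bound follows from the chain rule. By
\eqref{eq:g},
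\[
-(\LL+\kappa)(a^2)=\zeta^2-\sigma\lam\chi^2g+O(\sigma^{-1}),
\]
which implies \eqref{eq:weight}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hypoellipticity of Admissible Operators}\label{sec:hypo}

The goal of this section is to prove:

\begin{thm}\label{thm:hypo}
Let $\lam$ be confining on $U$ and let $P$ be admissible. If $u\in\mathcal D'(M)$ and
$Pu\in C^\infty(U)$, then $u\in C^\infty(U)$.
\end{thm}

We need two a priori estimates. The first is a form of Kohn's observation that the
Levi form is a subelliptic multiplier.

\begin{lem}\label{lem:mult}
For $v\in H^1(M)$, $\int_M\lam|v|^2\leq C\tn v_{-1/2}^2$.
\end{lem}

\begin{proof}
Expanding $\Lambda^2$ in $I=\Lambda^2\Lambda^{-2}$ gives
$I=TE_0+X_1E_1+X_2E_2+E_3$ with $E_j\in\Psi^{-1}$. Multiply by $\lam$, use
\eqref{eq:levi} to express $\lam T$ through $[X_1,X_2]$, $X_1$ and $X_2$, and commute.
With the convention $X_0=I$, we obtain
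$\lam I=\sum_{i,j=0}^2X_i^*E_{ij}X_j$ with $E_{ij}\in\Psi^{-1}$.
\end{proof}

\begin{lem}\label{lem:energy}
There is an absolute constant $k$ with the following property. Given a bounded family
of admissible operators, there are $\kappa\geq1$ and $C$ so that
\begin{multline*}
\sum_{j=1}^2\|aX_jv\|^2-\int_M\big(\LL(a^2)+\kappa a^2\big)|v|^2\\
\leq\|aPv\|^2+C\|a\|_{C^k}^2\Big(\|v\|_{-1/2}^2+\sum_{j=1}^2\|X_jv\|_{-1}^2\Big)
\end{multline*}
for all $P$ in the family, all real $a\in C^\infty(M)$ and all $v\in H^2(M)$.
\end{lem}

\begin{proof}
Write $\LL^*=\LL'+c_0$, where $\LL'$ has the form \eqref{eq:L} and $c_0$ is a
function. After changing the $A_j$, we have
$P=-\LL'+\mu\Lambda+\sum_{j=0}^2A_jX_j$, again with $X_0=I$. Integrating
\[
-2\Rre(\bar v\LL'v)=2\sum_{j=1}^2|X_jv|^2-\LL'|v|^2
\]
against $a^2$ gives
\[
-2\Rre(\LL'v,a^2v)=2\sum_{j=1}^2\|aX_jv\|^2-\int_M\big(\LL(a^2)-c_0a^2\big)|v|^2.
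\]
Next, let $b=\mu a^2\geq0$. In the identity
\[
b\Lambda+\Lambda b=2\Lambda^{1/2}b\Lambda^{1/2}+[\Lambda^{1/2},[\Lambda^{1/2},b]],
\]
the first term on the right is nonnegative and the second has order $-1$. Hence
\[
2\Rre(\mu\Lambda v,a^2v)\geq-C\|a\|_{C^k}^2\|v\|_{-1/2}^2.
\]
Finally, $[a,A_j]$ has order $-1$, so for $j=0,1,2$,
\[
\|aA_jX_jv\|\leq C\|aX_jv\|+C\|a\|_{C^k}\|X_jv\|_{-1}.
\]
The number $k$ of derivatives needed in these two commutator bounds depends only on
the dimension. We add the three contributions, use
$2\Rre(Pv,a^2v)\leq\|aPv\|^2+\|av\|^2$, and absorb the products
$C\|aX_jv\|\,\|av\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hypo}]
Take $k$ from Lemma \ref{lem:energy} and $\beta$ from Proposition \ref{prop:weight},
and let $\gamma=1/(2\beta+2)$. It is enough to show that
\[
u\in H^s_{\mathrm{loc}}(U)\quad\text{implies}\quad
u\in H^{s+\gamma/4}_{\mathrm{loc}}(U).
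\]
Fix real $\zeta,\chi,\chi_1\in C_c^\infty(U)$ with $\chi=1$ near $\supp\zeta$ and
$\chi_1=1$ near $\supp\chi$. For $t\in\{s,s+\frac12\}$ and $0<\ep<1$, let
\[
\Lambda_\ep=\Lambda^t(1+\ep\Lambda)^{-3},\qquad v=\Lambda_\ep(\chi_1u)\in H^2(M),
\qquad P_\ep=\Lambda_\ep P\Lambda_\ep^{-1}.
\]
The operators $(1+\ep\Lambda)^{-1}$ are bounded in $\Psi^0$, and the operators
$\ep(1+\ep\Lambda)^{-1}$ are bounded in $\Psi^{-1}$. From
\[
(1+\ep\Lambda)^{-1}Q(1+\ep\Lambda)=Q+\ep(1+\ep\Lambda)^{-1}[Q,\Lambda],
\]
we see that $\Lambda_\ep Q\Lambda_\ep^{-1}-Q$ is bounded in $\Psi^{m-1}$ when
$Q\in\Psi^m$. Therefore $\{P_\ep\}$ is a bounded admissible family. Moreover,
$P(\chi_1u)$ is smooth near $\supp\chi$, so $P_\ep v=\Lambda_\ep P(\chi_1u)$ is bounded
on $\supp\chi$, uniformly in $\ep$.

First take $t=s$ and $a=\zeta$ in Lemma \ref{lem:energy}. Since $\|v\|\leq C$, we get
$\|\zeta X_jv\|\leq C$. Letting $\ep\to0$ and varying $\zeta$ shows that
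$X_ju\in H^s_{\mathrm{loc}}(U)$.

Now take $t=s+\frac12$. By the previous step, $\tn v_{-1/2}\leq C$. By the spectral
theorem, $\|v\|^2\leq C\ep^{-1}$. Let $\kappa$ be the constant of Lemma
\ref{lem:energy} for $\{P_\ep\}$, and let $a$ be the corresponding weight from
Proposition \ref{prop:weight}. Using Lemma \ref{lem:mult} in the last step, we have
\begin{align*}
\|\zeta v\|^2
&\leq\|aP_\ep v\|^2+C\sigma^{2\beta}\tn v_{-1/2}^2
+\sigma\int_M\lam a^2|v|^2+C\sigma^{-1}\|v\|^2\\
&\leq C\sigma^{2\beta+1}+C\sigma^{-1}\ep^{-1}.
\end{align*}
The choice $\sigma=\ep^{-\gamma}$ gives $\|\zeta v\|^2\leq C\ep^{\gamma-1}$. Since
$[\zeta,\Lambda_\ep]$ is bounded in $\Psi^{s-1/2}$, the same bound holds for
$\|\Lambda_\ep(\zeta u)\|^2$. Thus, the spectral projection of $\zeta u$ to
$\{\ep^{-1}\leq\Lambda<2\ep^{-1}\}$ has $H^s$ norm $O(\ep^{\gamma/2})$. Summing over
dyadic $\ep$ shows that $\zeta u\in H^{s+\gamma/4}$.
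\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $\rho$ be the signed distance to $M$, negative in $\Omega$, and let
$\rho_j=\p\rho/\p z_j$. Let $\mathcal P$ be the Poisson operator of $\Omega$, and
define
\[
Qg=4\sum_{j=1}^2\frac{\p}{\p\bar z_j}\mathcal P(\rho_jg)\Big|_M.
\]
The following lemma is a version of the factorization in \cite{CNS92}. We give the
computation since we need the exact form of the lower order terms.

\begin{lem}\label{lem:Q}
The operator $|X_1|^2(\Lambda-iT+\lam/2)\,Q$ is admissible.
\end{lem}

\begin{proof}
Let $\mathcal N$ be the Dirichlet-to-Neumann operator. By \cite[Chapter 12, Appendix
C]{Ta96}, $\mathcal N-\Lambda$ is classical of order zero, with principal symbol
$\frac12\big(\II(\xi,\xi)/|\xi|^2-\operatorname{tr}\II\big)$. This equals $-\lam/2$ on
$\Sigma^\pm$.

The vector field $\bar L=\bar\rho_2\p_{\bar z_1}-\bar\rho_1\p_{\bar z_2}$ is
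tangential, and
\[
\p_{\bar z_1}=\bar\rho_1(\nu+iT)+4\rho_2\bar L,\qquad
\p_{\bar z_2}=\bar\rho_2(\nu+iT)-4\rho_1\bar L.
\]
Since $|\rho_1|^2+|\rho_2|^2=\frac14$ and
$\rho_2\bar L\rho_1-\rho_1\bar L\rho_2=\lam/16$, it follows that
\[
Q=\mathcal N+iT+\lam+4\sum_{j=1}^2\bar\rho_j[\mathcal N+iT,\rho_j].
\]
The symbol $|\xi|\mp\xi(T)$ vanishes to second order on $\Sigma^\pm$. In particular,
the principal symbols of the commutators vanish on $\Sigma^+$. Thus
$Q=\Lambda+iT+R$, where $R$ has order zero and principal symbol $\lam/2$ on
$\Sigma^+$. We compute
\[
(\Lambda-iT+\tfrac\lam2)Q=\Lambda^2+T^2+i[\Lambda,T]+(\Lambda-iT)R+\tfrac\lam2Q.
\]
By \eqref{eq:levi}, $\Lambda^2+T^2=1+e_1^*e_1+e_2^*e_2$. The principal symbol of
$[\Lambda,T]=[\Lambda\pm iT,T]$ vanishes on $\Sigma^\pm$. The principal symbol of the
sum of the last two terms equals $\lam|\xi|$ on both $\Sigma^+$ and $\Sigma^-$. This
proves the lemma, with $\mu=|X_1|^2\lam$.
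\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The hypothesis passes to open subsets, so it suffices to treat $U$ itself.

Let $u=u_1d\bar z_1+u_2d\bar z_2$ be such that $u$ and $\dbar u$ belong to
$\Dom\dbar^*$ and $\triangle u$ is smooth up to $U$. We claim that $u$ is smooth up to
$U$. Since $\triangle u\in H^{-1}(\Omega)$, we can write $u=u'+u''$, where the
coefficients of $u'$ are in $H^1_0(\Omega)$ and those of $u''$ are harmonic and in
$L^2(\Omega)$. By local regularity of the Dirichlet problem, $u'$ is smooth up to $U$.

The form $u''$ and its derivatives have distributional boundary values. The condition
$u\in\Dom\dbar^*$ says that $\rho_1u_1''+\rho_2u_2''=0$ on $M$. Hence
\[
u_1''=\mathcal P(\rho_2g)\qquad\text{and}\qquad u_2''=-\mathcal P(\rho_1g)
\]
for some $g\in\mathcal D'(M)$. The condition $\dbar u\in\Dom\dbar^*$ says that
$\p_{\bar z_1}u_2-\p_{\bar z_2}u_1\in H^1_0(\Omega)$, so $Qg$ is smooth on $U$. By
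Lemma \ref{lem:Q} and Theorem \ref{thm:hypo}, $g$ is smooth on $U$. The claim follows.

Taking $u=Nf$ proves the result for $N$. For the Bergman projection, H\"ormander's
theorem lets us write $f-\BB f=\dbar^*u$ with $\dbar u=0$. Then $\triangle u$ is a
constant multiple of $\dbar f$, and the claim applies again.

For the Szeg\H o projection $\mathcal S$, we use Kohn's microlocal argument. Let
$\bar L_0=e_1+ie_2$. This operator has closed range \cite{BS86,Ko86}, so
$v=f-\mathcal Sf$ can be written as $v=\bar L_0^*u$. If $f$ is smooth on $U$, then so
are $\bar L_0\bar L_0^*u$ and $\bar L_0^*\bar L_0v$. By ellipticity, the wave front
sets of $u$ and $v$ over $U$ lie in $\Sigma^+\cup\Sigma^-$. Modulo $e_1$, $e_2$ and
functions, \eqref{eq:levi} gives
\[
\bar L_0\bar L_0^*\equiv-e_1^2-e_2^2-i\lam T,\qquad
\bar L_0^*\bar L_0\equiv-e_1^2-e_2^2+i\lam T.
\]
Let $\Pi$ be classical of order zero, microlocally equal to $I$ near $\Sigma^+$ and to
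$0$ near $\Sigma^-$. The operator
\[
P=|X_1|^2\big(\bar L_0\bar L_0^*+\lam(\Lambda+iT)(I-\Pi)\big)
\]
is admissible and $P\Pi u$ is smooth on $U$. By Theorem \ref{thm:hypo}, the wave front
set of $u$, and hence of $v$, misses $\Sigma^+$ over $U$. The same argument for
$\bar L_0^*\bar L_0$, with the signs reversed, removes $\Sigma^-$ from the wave front
set of $v$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Operators $\Box_\tau$ on the Base of a Hartogs Domain}\label{sec:planar}

For $\tau=1,2,\dots$ and $z=x+iy$, set
\[
\Zb=\frac{\p}{\p\bar z}+\tau\frac{\p\phi}{\p\bar z},\qquad A=(-\phi_y,\phi_x),\qquad
\Box_\tau=4\Zb\Zb^*=(-i\nabla-\tau A)^2+\tau B.
\]
The diamagnetic and Poincar\'e inequalities give
\begin{equation}\label{eq:basic}
\|f\|\leq C\|\Zb^*f\|,\qquad f\in C_c^\infty(D),
\end{equation}
with $C$ independent of $\tau$. We will often use elliptic estimates on discs of
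radius $1/\tau$. They show that, on compact sets, each derivative of a solution of
$\Zb f=0$ or $\Box_\tau f=0$ is bounded by a power of $\tau$ times a local $L^2$ norm
of $f$.

Let $V\Subset D$ be a disc with exit time $\ex_V$. By the Feynman-Kac-It\^o formula
(see \cite{Si79}, and \cite{Ra06} for its application to these operators), the bounded
solution of $\Box_\tau u=0$ in $V$ with bounded measurable boundary values $f$ is
\begin{equation}\label{eq:FKI}
u(z)=\EE_z\Big[\exp\Big(-i\tau\int_0^{\ex_V}A\cdot d\omega
-\tau\int_0^{\ex_V}B\,ds\Big)f(\omega_{\ex_V})\Big].
\end{equation}
Since $\dv A=0$, the It\^o and Stratonovich integrals in \eqref{eq:FKI} agree.

\begin{defn}
We say that $\Box_\tau$ has \emph{rapid decay} if, for every disc $V\Subset D$, every
sequence $u_\tau$ with $\Box_\tau u_\tau=0$ and $|u_\tau|\leq1$ in $V$ is negligible on
compact subsets of $V$.
\end{defn}

\subsection{Rapid decay and regularity over the base}

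\begin{prop}\label{prop:equiv}
The projection $\BB$ is regular over the base if and only if $\Box_\tau$ has rapid
decay. If $N$ is regular over the base, then $\Box_\tau$ has rapid decay.
\end{prop}

\begin{proof}
Let $S_\tau$ be the orthogonal projection of $L^2(D)$ onto $\ker\Zb$. The maps
$I_\tau g=\sqrt{\tau/\pi}\,g(z)e^{\tau\phi(z)}w^{\tau-1}$ are isometries of $L^2(D)$
into $L^2(\Omega_\phi)$ with orthogonal ranges. They satisfy
\[
\BB=\sum_\tau I_\tau S_\tau I_\tau^*\qquad\text{and}\qquad
\dbar I_\tau g=(I_\tau\Zb g)\,d\bar z.
\]
If $f\in L^2$ is smooth up to the boundary over $W$, then $I_\tau^*f$ is negligible in
$L^2_{\mathrm{loc}}(W)$. Indeed, near the boundary we integrate by parts in $\arg w$,
and elsewhere $|e^\phi w|^\tau$ is exponentially small. For holomorphic $f$ the
converse follows from the elliptic estimates.

Consequently, $\BB$ is regular over the base if and only if
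\begin{equation}\label{eq:S}
\|1_KS_\tau1_{D\setminus W}\|\ \text{is negligible for all open $W\subset D$ and
compact $K\subset W$.}
\end{equation}
To see the necessity, apply $\BB$ to $\sum\tau^{-1}I_\tau g_\tau$, where the $g_\tau$
are unit vectors which vanish on $W$ and nearly attain the norm.

Assume rapid decay, and let $g$ be a unit vector which vanishes on $W$. By
\eqref{eq:basic}, $g-S_\tau g=\Zb^*u$ with $\|u\|\leq C$. On $W$, we have
$\Box_\tau u=0$ and $S_\tau g=-\Zb^*u$. This gives \eqref{eq:S}.

For the other direction, let $\Box_\tau u_\tau=0$ and $|u_\tau|\leq1$ in $V$. We first
show that
\begin{equation}\label{eq:Zu}
\Zb^*u_\tau\ \text{is negligible in }L^2_{\mathrm{loc}}(V).
\end{equation}
Let $\chi\in C_c^\infty(V)$ equal $1$ on an open set $W$, and set
$v_\tau=\Zb^*(\chi u_\tau)$ and $g_\tau=\Zb v_\tau$. Both are $O(\tau)$,
$S_\tau v_\tau=0$, and $g_\tau=0$ on $W$.

If $N$ is regular over the base, let $f=\sum\tau^{-3}I_\tau v_\tau$. Then
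$f=\dbar^*N\dbar f$ and $\dbar f$ vanishes over $W$. Hence $f$ is smooth up to the
boundary over $W$, and \eqref{eq:Zu} follows.

If instead \eqref{eq:S} holds, then on compact sets the kernel $S_\tau(z,\zeta)$ is
polynomially bounded, and it is negligible away from the diagonal. Also,
$S_\tau(\zeta,\zeta)\geq c>0$ by the Ohsawa-Takegoshi theorem \cite{OT87}, applied to
extension from a point. The function
\[
f_\tau(z)=\frac1\pi\int_D\frac{S_\tau(z,\zeta)}{S_\tau(\zeta,\zeta)}\,
\frac{g_\tau(\zeta)}{z-\zeta}\,d^2\zeta
\]
solves $\Zb f_\tau=g_\tau$. It is polynomially bounded in $L^2(D)$ and negligible on
compact subsets of $W$. Since $v_\tau=f_\tau-S_\tau f_\tau$, \eqref{eq:S} gives
\eqref{eq:Zu}.

It remains to pass from \eqref{eq:Zu} to $u_\tau$. The function $B$ cannot vanish
identically on $V$. If it did, we could write $\phi=\Rre h$ with $h$ holomorphic, and
$u_\tau=cze^{i\tau\Imm h}$ would contradict \eqref{eq:Zu}. Let $F$ be a M\"obius map of
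$V$ onto the unit disc which vanishes at a point where $B>0$. By \eqref{eq:FKI} and
Lemma \ref{lem:kill}, $u_\tau$ is negligible on $\{|F|\leq\theta_0\}$ for some
$\theta_0>0$.

Let $\theta_0<\theta_1<\theta_2<1$, and let $\chi\in C_c^\infty(\{0<|F|<1\})$ equal $1$
on $\{\theta_0\leq|F|\leq\theta_2\}$. Fix $n$ and put $m=\lfloor n\log\tau\rfloor$.
Multiplication by $\bar F^{-m}$ commutes with $\Zb^*$, so \eqref{eq:basic} for
$\chi\bar F^{-m}u_\tau$ yields
\[
\theta_1^{-m}\|u_\tau\|_{L^2(\theta_0\leq|F|\leq\theta_1)}\leq C\theta_2^{-m}
+\text{a negligible term}.
\]
Since $n$ and $\theta_1$ are arbitrary, $\Box_\tau$ has rapid decay.
\end{proof}

\subsection{A lower bound for the path integral}
Given a disc $V$ and a starting point $z\in V$, write
\[
p(G)=\PP_z\{\omega_s\in G\text{ for all }s\leq\ex_V\}.
\]

\begin{prop}\label{prop:lower}
Let $V$ be a disc with $2V\Subset D$, and let $n>0$. Suppose that for infinitely many
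$\tau$ there are a starting point $z\in\frac12\overline V$ and open sets
$G\subset G'\subset\C$ so that:
\begin{enumerate}
\item[(i)] $p(G)\geq\tau^{-n}$ and $p(G')\leq\frac54p(G)$;
\item[(ii)] $B\geq\tau^{-1/2}$ within distance $\tau^{-1/10}$ of
$\overline V\setminus G'$;
\item[(iii)] $\tau B=f_0+f_1+\dots+f_q$ almost everywhere on $2V$, where
$0\leq f_0\leq\tau^{-1/10}$, and each $f_j$ with $j\geq1$ is bounded, is supported in a
compact convex set disjoint from $G$, and has $\int_\C f_j\in2\pi\Z$.
\end{enumerate}
Then $\Box_\tau$ does not have rapid decay.
\end{prop}

\begin{proof}
Extend $f_0$ by zero outside $2V$, and let $h_j=\frac1{2\pi}\log|\cdot|*f_j$. Then
$\tau\phi-\sum h_j$ is harmonic on $2V$. For $j\geq1$, the harmonic conjugate of $h_j$
is well defined modulo $2\pi$ on $G$. Thus, on $G\cap2V$,
\[
\tau A=\nabla\theta+A',\qquad A'=(-\p_yh_0,\p_xh_0),
\]
where $e^{i\theta}$ is single valued and smooth, $\dv A'=0$ and
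$|A'|\leq C\tau^{-1/10}$. Define $u$ by \eqref{eq:FKI} with $f=1_Ge^{i\theta}$. Then
$|u|\leq1$. We divide the paths from $z$ into three classes.

For a path which stays in $G$, the integrand is
\[
e^{i\theta(z)}\exp\Big(-i\int_0^{\ex_V}A'\cdot d\omega-\int_0^{\ex_V}f_0\,ds\Big).
\]
Outside an event of negligible probability, $\ex_V\leq\tau^{-1/20}\tau^{1/10}$. In that
case the second integral is at most $\tau^{-1/20}$, and the first has quadratic
variation at most $C\tau^{-3/20}$. By the exponential martingale inequality, the
integrand is within $\frac14$ of $e^{i\theta(z)}$ except with negligible probability.

The paths which stay in $G'$ but not in $G$ contribute at most $\frac14p(G)$.

A path which leaves $G'$ contributes only if it ends in $G$, where
$B\leq\tau^{-1}$. By (ii), it must first cross a disc of radius $\tau^{-1/10}$ on which
$B\geq\tau^{-1/2}$. By \eqref{eq:exit}, this takes time at least $\tau^{-1/4}$ except
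with negligible probability, and then the integrand is at most $\exp(-\tau^{1/4})$.

Altogether, $|u(z)|\geq\frac12p(G)$ up to a negligible term, so
$|u(z)|\geq\frac13\tau^{-n}$ for infinitely many $\tau$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

If $\triangle\phi$ is confining, then so is the larger function
$\triangle(\phi+\psi)$. Lemma \ref{lem:kill} and \eqref{eq:FKI} give rapid decay, so
(a) implies (b) by Proposition \ref{prop:equiv}.

For the other implications we need to know that paths in $\{B<\delta\}$ avoid the thin
parts of this set. Given an integer $m\geq1$, let
\[
\ell=\delta^{1/m}\qquad\text{and}\qquad
E=\Big\{z:\max_{|\zeta-z|\leq\ell}B(\zeta)<\delta^{1/2}\Big\}.
\]

\begin{lem}\label{lem:thick}
Fix $m$ and a compact $K\subset D$. Then
$\PP_z\{B(\omega_s)<\delta\text{ for all }s\leq\ell^2\}$ is negligible, uniformly for
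$z\in K\setminus E$.
\end{lem}

\begin{proof}
Let $q$ be the Taylor polynomial of $B$ at $z$ of degree $m-1$. On the disc
$V=D(z,\ell)$ we have $|B-q|\leq C\delta$ and $\sup|q|\geq\frac12\delta^{1/2}$. The
Remez inequality of Brudnyi and Ganzburg \cite{BG73} states that
\[
\sup_V|q|\leq(8|V|/|Z|)^m\sup_Z|q|
\]
for measurable $Z\subset V$. Hence $Z=V\cap\{B<\delta\}$ has area at most
$\eta\ell^2$, where $\eta=C\delta^{1/(2m)}$.

From any starting point, the probability of being in $Z$ after time $\eta\ell^2$ is at
most $1/(4\pi)$. By the Markov property, the probability of remaining in $Z$ until
time $\eta^{1/2}\ell^2$ is at most $C\exp(-c\eta^{-1/2})$. By \eqref{eq:exit}, the same
bound holds for the probability of leaving $V$ by that time.
\end{proof}

\subsection{Construction of the perturbation}
Assume that $B$ is not confining. Then there are $r$, $n$, a sequence $\delta\to0$ and
points $z_\delta$ converging in $D$, so that the path from $z_\delta$ stays in
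$\{B<\delta\}$ up to time $\ex_r$ with probability at least $\delta^n$. Let $V$ be a
disc about the limit point, of radius at most $r/4$, with $3V\Subset D$. All
probabilities $p(\cdot)$ refer to $V$ and $z_\delta$.

After any time $s\leq\ex_V$, the path must still cover a distance $r/2$ before time
$\ex_r$. Apply the strong Markov property at the first visit to
$\overline V\setminus E$. By \eqref{eq:exit} and Lemma \ref{lem:thick}, the set
$E'=E\cap\overline V$ satisfies
\begin{equation}\label{eq:pE}
p(E')\geq\tfrac12\delta^n
\end{equation}
for each fixed $m$ and all small $\delta$ in the sequence.

Let $F$ be the set of points of $\overline V$ at which $B$ vanishes to infinite order.
By Taylor's theorem, $F\subset E'$ for small $\delta$. On the other hand, let $W$ be an
open neighborhood of $F$. On $\overline V\setminus W$ the order of vanishing is bounded
by some $m_0$, so there $\max_{|\zeta-z|\leq\ell}B\geq c\ell^{m_0}$. Thus,
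$E'\subset W$ if $m>2m_0$ and $\delta$ is small.

We construct inductively increasing integers $\tau_k$ and functions
$0\leq b_k\in C_c^\infty(3V)$ which vanish near $F$. The index starts at an arbitrary
$k_1\geq1$, with $\tau_{k_1-1}=1$. At step $k$, we fix a large $m>100(k+2)$ and then
take $\delta$ small. We may assume that the earlier $b_j$ vanish within distance
$\ell$ of $E'$. Put
\[
\tau=\tau_k=\lfloor\delta^{-1/4}\rfloor\qquad\text{and}\qquad h=\ell^2\geq\tau^{-1/10}.
\]

Tile $\C$ by closed squares of side $h$. For $1\leq i\leq\ell^{-1/2}$, let $G^i$ be the
interior of the union of the squares at distance at most $10ih$ from $E'$. These sets
increase with $i$, contain $E'$, and lie within distance $\ell/2$ of $E'$. Since
$\ell^{-1/2}$ is much larger than $\log(1/\delta)$, \eqref{eq:pE} implies that
$p(G^{i+1})\leq\frac54p(G^i)$ for some $i$. Let $G=G^i$ and $G'=G^{i+1}$, and observe
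that $\dist(G,\C\setminus G')\geq8h$.

Choose $\chi\geq0$ which equals $1$ within distance $h$ of $\overline V\setminus G'$,
is supported within distance $3h$ of this set, and satisfies
$\|\chi\|_{C^k}\leq Ch^{-k}$. Let $\mathcal Q$ be the collection of squares which meet
$2V$ and are disjoint from $G$. For $Q\in\mathcal Q$, let $\chi_Q\geq0$ be a rescaled
bump function supported in the interior of $Q$, with integral $1$. Set
\[
b_k=\tau^{-1/2}\chi+\sum_{Q\in\mathcal Q}c_Q\chi_Q,
\]
where $c_Q\in[0,2\pi/\tau)$ is chosen so that
\[
f_Q=\tau\Big(B+\sum_{j\leq k}b_j\Big)1_Q
\]
has integral in $2\pi\Z$. Then $b_k=0$ on the open set $G\supset F$, and
\[
\|b_k\|_{C^k}\leq C\tau^{-1/2}h^{-k-2}\leq C\delta^{\frac18-\frac{2k+4}m}
\leq2^{-k}\tau_{k-1}^{-2}
\]
once $\delta$ is small. This completes step $k$.

Let $\psi=\frac1{2\pi}\log|\cdot|*\sum b_k$. It is smooth and subharmonic, and it tends
to $0$ in $C^\infty(\overline D)$ as $k_1\to\infty$. We check the hypotheses of
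Proposition \ref{prop:lower} for $\phi+\psi$ at $\tau=\tau_k$. Condition (i) holds with
exponent $5n$, and (ii) holds because of the term $\tau^{-1/2}\chi$. In (iii) we use
the functions $f_Q$, and what remains is
\[
f_0=\tau B1_G+\tau\sum_{j>k}b_j\leq\tau\delta^{1/2}+\tau^{-1}\leq2\tau^{-1}.
\]
Thus rapid decay fails. By Proposition \ref{prop:equiv}, neither $\BB$ nor $N$ is
regular over the base on $\Omega_{\phi+\psi}$. In particular, each of (b) and (c)
implies (a).

\subsection{Motion along the fibers}
It remains to prove that (a) implies (c) when $B\geq c\exp(-|y|^{-\alpha})$. Both
hypotheses pass to $\phi+\psi$, so we may take $\psi=0$. By Theorem \ref{thm:main}, it
is enough to show that $\lam$ is confining over each small square in $D$. Only squares
centered on the real axis need an argument.

Write $w=e^{-\phi+it}$ on $M$. Then $H$ is the kernel of $dt+A_1dx+A_2dy$. Let $Y_1$
and $Y_2=JY_1$ be the lifts of $\p_x$ and $\p_y$ to $H$. Over the square,
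$Y_1^2+Y_2^2$ agrees with an operator of the form \eqref{eq:L}, and its diffusion
projects to planar Brownian motion. Write
\[
A=A'+\nabla g,\qquad A'=\Big(-\int_0^yB(x,y')\,dy',\,0\Big).
\]
In the coordinate $t'=t+g(z)$, the lifted path satisfies
\begin{equation}\label{eq:dt}
dt'=-A'\cdot d\omega-\dv A'\,ds.
\end{equation}

Let $\mathfrak s_r$ be the first time that $z$ or $t'$ has moved by $r$. We must show
that the event $\mathcal A=\{B<\delta\text{ up to time }\mathfrak s_r\}$ has negligible
probability. Put $L=\log(1/\delta)$ and $m=4m'$, where $m'\geq3\alpha$ is an integer.
After removing from $\mathcal A$ events of negligible probability, we have the
following three properties.
\begin{itemize}
\item The coordinate which has moved by $r/2$ at time $\mathfrak s_{r/2}$ is $t'$,
because $B$ is confining.
\item We have $\mathfrak s_{r/2}\leq L^2$, by \eqref{eq:exit}.
\item The planar path stays in $E$ up to time $\mathfrak s_{r/2}$, by Lemma
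\ref{lem:thick} and the argument for \eqref{eq:pE}.
\end{itemize}

At a point $z\in E$, the Taylor polynomial of $B$ of degree $m-1$ is $O(\delta^{1/2})$
on $D(z,\ell)$. Therefore all derivatives of $B$ of order at most $m'$ are
$O(\delta^{1/4})$ at $z$. The lower bound on $B$ gives $|y|\leq CL^{-1/\alpha}$.
Expanding $B$ about $z$, we obtain
\[
|A'(z)|+|\dv A'(z)|\leq C(\delta^{1/4}+|y|^{m'})\leq CL^{-3}.
\]
Up to time $\mathfrak s_{r/2}$, the drift in \eqref{eq:dt} therefore contributes
$O(L^{-1})$, and the martingale part has quadratic variation $O(L^{-4})$. The
probability that $t'$ nevertheless moves by $r/2$ is at most $2\exp(-cL^4)$, which is
negligible. This proves Theorem \ref{thm:sharp}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:AB}}\label{sec:AB}

Let $D=D(0,10)$ and $\phi_*=-\frac12\log(100-|z|^2)$, so that $\Omega_{\phi_*}$ is a
ball. Let $\chi_*\geq0$ be smooth, vanish exactly on $[-1,1]^2$, and equal $1$ for
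$|z|\geq3$. Put $B_*=\chi_*\triangle\phi_*$. If $0\leq b\in C^\infty(\C)$, then
$B_*+b=\triangle\phi$ for some $\phi\in\phi_*+C^\infty(\C)$, and $\Omega_\phi$ is
smooth, bounded and pseudoconvex.

Fix a large $k_0$. For $k\geq k_0$, let $\mathcal Q_k$ be the partition of $[-2,2]^2$
into closed squares $Q$ of side $5^{-k}$, with centers $z_Q$. Set
\[
R_k=2^{4^k},\qquad r_k=e^{-3^k},\qquad
\chi(z)=c\exp\big(-(1-|z|^2)^{-1/2}\big)1_{\{|z|<1\}},
\]
where $c$ is chosen so that $\int\chi=1$. For $s\in[1,2]$ and $t=(t_Q)$ with
$1\leq t_Q\leq1+\ep$, define
\[
B_t=B_*+\sum_{k\geq k_0}\sum_{Q\in\mathcal Q_k}\frac{2\pi t_Q}{R_k}\,
\frac1{(sr_k)^2}\,\chi\Big(\frac{z-z_Q}{sr_k}\Big).
\]
The series converges in $C^\infty$ because $r_k=R_k^{-o(1)}$. We take $\phi_0$ to
correspond to $t_Q\equiv1$, and $\phi_1$ to a random choice of $t$. The inequalities in
Theorem \ref{thm:AB} are then clear. By Proposition \ref{prop:equiv}, the theorem
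follows from the next two lemmas.

\begin{lem}
If $t_Q\equiv1$, then for almost every $s$, $\Box_\tau$ does not have rapid decay.
\end{lem}

\begin{proof}
Let $V=D(0,\frac12)$. Let $G_k(s)$ be the complement of the closed discs of radius
$sr_i$ about $z_Q$, where $Q\in\mathcal Q_i$ and $i\leq k$. Let $h(z)$ be the
probability $p(G_k(2))$ for the starting point $z$. It is harmonic on $V\cap G_k(2)$
and takes its maximum value $1$ on $\p V\cap G_k(2)$.

Taking the minimum of logarithmic cutoffs, we find a Lipschitz function $\zeta$ which
vanishes on the concentric discs of radius $3r_i$, equals $1$ outside those of radius
$\sqrt{r_i}$, and satisfies
\[
\int|\nabla\zeta|^2\leq C\sum_{i\leq k}\frac{25^i}{3^i}\leq C9^k.
\]
For $\eta>0$, the function $v=\log(h+\eta)$ satisfies $|\nabla v|^2=-\triangle v$ and
has nonnegative outer normal derivative on $\p V\cap G_k(2)$. An integration by parts
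gives
\[
\int_V\zeta^2|\nabla v|^2\leq4\int|\nabla\zeta|^2\leq C9^k.
\]
Since $\sum_{i\geq k_0}5^i\sqrt{r_i}$ is small, $\zeta=1$ on the line $\Imm z=y$ for at
least half of the $y\in[-\frac14,\frac14]$, and $h>0$ on these lines. Let $\eta\to0$.
By Fubini's theorem and the Cauchy-Schwarz inequality, $\log h$ varies by at most
$C3^k$ on one of the lines. This gives a point $z_k\in\frac12\overline V$ with
$h(z_k)\geq\exp(-C3^k)$.

Use $z_k$ as the starting point. The function $g_k(s)=-\log p(G_k(s))$ is nondecreasing
on $(0,2]$ with values in $[0,C3^k]$. Hence
\[
\sum_k\int_1^2\big(g_k(s)-g_k(s-4^{-k})\big)\,ds\leq C\sum_k(3/4)^k<\infty,
\]
and $g_k(s)-g_k(s-4^{-k})\to0$ for almost every $s$.

For such an $s$, we apply Proposition \ref{prop:lower} with
\[
\tau=R_k^3,\qquad G=G_k(s),\qquad G'=G_k(s-4^{-k}).
\]
Condition (i) holds with $n=1$ for large $k$. Since
$\tau^{-1/10}\leq\frac124^{-k}r_k$, at points within distance $\tau^{-1/10}$ of
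$\C\setminus G'$ we have
\[
B_t\geq cR_k^{-1}\exp(-2^{k+1})\geq\tau^{-1/2},
\]
which is (ii). For (iii), note that $B_*=0$ on $2V$. Each bump of generation $i\leq k$
contributes the flux $2\pi\tau/R_i\in2\pi\Z$. The later generations contribute at most
\[
C\tau\sum_{i>k}R_i^{-1}r_i^{-2}=\tau^{-1/3+o(1)}
\]
to $\tau B_t$.
\end{proof}

\begin{lem}
Fix $s$. If the $t_Q$ are independent and uniformly distributed on $[1,1+\ep]$, then
almost surely $\Box_\tau$ has rapid decay.
\end{lem}

\begin{proof}
Given a large $\tau$, choose $k$ with $R_{k+1}\leq\tau<R_{k+2}$, and let $d=5^{-k}$.
For $Q\in\mathcal Q_k$ and $d/4<r<d/2$, set
\[
\Phi_Q(r)=\frac\tau{2\pi}\int_{D(z_Q,r)}B_t.
\]
Let $\theta=2^{-13}$. Call $Q$ \emph{good} if $\dist(\Phi_Q(r),\Z)\geq\theta$ for at
least half of these $r$, and \emph{bad} otherwise.

We first show that bad squares are sparse. Condition on all generations other than the
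$k$th. Then $\Phi_Q(r)$ equals $\tau t_Q/R_k$ plus a constant, so it is uniformly
distributed on an interval of length at least $1$. It lies within $\theta$ of $\Z$ with
probability at most $4\theta$. Thus the squares are bad independently, each with
probability at most $8\theta=2^{-10}$.

Let $n=k4^k$. A \emph{chain} is a sequence of $n$ distinct squares of $\mathcal Q_k$,
each touching the next. There are at most $16\cdot25^k8^n$ chains. The probability that
some chain is at least half bad for some $\tau\in[R_{k+1},R_{k+2})$ is at most
\[
R_{k+2}\cdot16\cdot25^k\,8^n\,2^n\,2^{-5n}=16\cdot25^k\,2^{(16-k)4^k}.
\]
By the Borel-Cantelli lemma, almost surely every chain is at least half good for all
large $\tau$.

Next, let $\Box_\tau u=0$ near $3Q$. We claim that if $Q$ is good, then
\begin{equation}\label{eq:contract}
\max_Q|u|\leq(1-c)\max_{3Q}|u|
\end{equation}
for an absolute constant $c>0$. We start from the identity
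\begin{equation}\label{eq:sub}
\triangle|u|^2=2|(\nabla-i\tau A)u|^2+2\tau B_t|u|^2.
\end{equation}
On the circle $|z-z_Q|=r$, the tangential part of $-i\nabla-\tau A$ has eigenvalues
$(j-\Phi_Q(r))/r$, $j\in\Z$. This is the observation behind the Hardy inequality of
Laptev and Weidl \cite{LW99}.

Rescale so that $d=1$ and $\max_{3Q}|u|=1$, and let $Z$ be the union of the circles on
which $\dist(\Phi_Q(r),\Z)\geq\theta$. The function $v=1-|u|^2$ is nonnegative and
superharmonic on $3Q$. For $z\in Q$, the weak Harnack inequality gives
$v(z)\geq c\int_Zv$. The Green function of $3Q$ gives
\[
v(z)\geq c\int_Z\triangle|u|^2\geq c\theta^2\int_Z|u|^2.
\]
Adding these, we get $v(z)\geq c\theta^2|Z|$, which proves \eqref{eq:contract}.

Now let $\Box_\tau u=0$ and $|u|\leq1$ in a disc $V$, and let $z$ lie in a fixed compact
subset of $V$. If $z\notin[-\frac32,\frac32]^2$, then $B_t\geq c$ on a disc of fixed
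radius about $z$, and $u(z)$ is negligible by \eqref{eq:FKI} and Lemma \ref{lem:kill}.

Otherwise, suppose $u(z)\neq0$ and let $Q_1\in\mathcal Q_k$ contain $z$. Let $Q_{j+1}$
be a square in $3Q_j$ on which $\max_{3Q_j}|u|$ is attained. Since $nd\to0$, we can take
$n$ steps inside $V\cap[-2,2]^2$. By \eqref{eq:sub}, the strong maximum principle and
the fact that $B_t(z_{Q_j})>0$, the numbers $\max_{Q_j}|u|$ increase strictly. Thus
$Q_1,\dots,Q_n$ is a chain, and \eqref{eq:contract} gives $|u(z)|\leq(1-c)^{n/2}$. This
is negligible because $n/\log\tau\to\infty$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{A Comparison With Superlogarithmic Estimates}\label{sec:compare}

Write $L=\log(1/\delta)$. If $B=\exp(-|y|^{-\alpha})$, then $\{B<\delta\}$ is a strip of
width $2L^{-1/\alpha}$, and the logarithm of the probability in \eqref{eq:confining} is
comparable to $-rL^{1/\alpha}$. Thus $B$ is confining exactly when $\alpha<1$. This is
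the threshold of \cite{KS85,Ch02}.

We now modify the example. Let $\{x_j\}_{j\geq3}$ be dense in $[-\frac12,\frac12]$, let
$z_j=x_j+4i\,2^{-j}$, and let $V_j=D(z_j,2^{-j})$. These discs are disjoint. Choose
$\chi\in C_c^\infty(D(0,1))$ with $0\leq\chi\leq1$ and $\chi=1$ on $D(0,\frac12)$. With
$B_*$ as in Section \ref{sec:AB}, set
\[
B=B_*+\exp\Big(-|y|^{-1/2}-\sum_j4^j\chi\big(2^j(z-z_j)\big)\Big).
\]
The function $B$ is smooth, $B\geq c\exp(-|y|^{-3})$, and $B=\triangle\phi$ for a smooth
domain $\Omega_\phi$.

\begin{prop}
The operator $N$ of $\Omega_\phi$ is locally regular in every open subset of $M$ lying
over $D$. However, if $g\in C^\infty(M)$ and
\begin{equation}\label{eq:log}
\|(\log\Lambda)(gv)\|\leq C\tn v_0\qquad\text{for all }v\in C^\infty(M),
\end{equation}
then $g$ vanishes on the whole surface lying over $[-\frac12,\frac12]$.
\end{prop}

\begin{proof}
The set $\{B<\delta\}$ is contained in the union of the strip $\{|y|<4L^{-2}\}$ and the
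discs $V_j$ with $4^j>L/2$. For small $\delta$, a path of diameter at least $r$ in this
set must lie in $\{|y|<7L^{-2}\}$. The probability of staying in that strip for time
$L^{-2}$ is $O(e^{-cL^2})$, and so is the probability of covering a distance $r$
sooner. Hence $B$ is confining, and Theorem \ref{thm:sharp} gives the first assertion.

For the second, let $\tau=\lfloor\exp(4^j)\rfloor$. On $\frac12V_j$ we have
$\tau B\leq1$, so there $\tau A=\nabla\theta+O(1)$. Let $v=\zeta(z)e^{i\theta+i\tau t}$,
where $\zeta$ is a rescaled bump function supported in $\frac12V_j$. Then
$\tn v_0\leq C2^j\|v\|$.

Suppose that $g$ does not vanish identically on the circle over some
$x\in[-\frac12,\frac12]$. Along a subsequence with $z_j\to x$, we have
$\|gv\|\geq c\|v\|$. An integration by parts in $t$ gives
$\|gv\|_{-1}\leq C\tau^{-1}\|v\|$. Therefore
$\|(\log\Lambda)(gv)\|\geq c4^j\|v\|$, which contradicts \eqref{eq:log}.
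\end{proof}

A cutoff function which separates two fibers over $[-\frac12,\frac12]$ has a horizontal
derivative which is nonzero somewhere on this surface. So the regularity in this example
cannot be obtained from a logarithmic estimate for the derivatives of a fixed cutoff
function.

\begin{thebibliography}{99}

\bibitem{BKZ14} L. Baracco, T. V. Khanh and G. Zampieri, \emph{Hypoellipticity of the
$\dbar$-Neumann problem at a point of infinite type}, Asian J. Math. 18 (2014).

\bibitem{BPZ15} L. Baracco, S. Pinton and G. Zampieri, \emph{Hypoellipticity of the
Kohn-Laplacian $\Box_b$ and of the $\dbar$-Neumann problem by means of subelliptic
multipliers}, Math. Ann. 362 (2015).

\bibitem{BM95} D. Bell and S. Mohammed, \emph{An extension of H\"ormander's theorem for
infinitely degenerate second-order operators}, Duke Math. J. 78 (1995).

\bibitem{Be96} B. Berndtsson, \emph{$\dbar$ and Schr\"odinger operators}, Math. Z. 221
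(1996).

\bibitem{BS86} H. Boas and M.-C. Shaw, \emph{Sobolev estimates for the Lewy operator on
weakly pseudo-convex boundaries}, Math. Ann. 274 (1986).

\bibitem{BG73} Yu. Brudnyi and M. Ganzburg, \emph{On an extremal problem for
polynomials in $n$ variables}, Math. USSR Izv. 7 (1973).

\bibitem{Ca81} D. Catlin, \emph{Necessary conditions for subellipticity and
hypoellipticity for the $\dbar$-Neumann problem on pseudoconvex domains}, in Recent
Developments in Several Complex Variables, Ann. of Math. Stud. 100, 1981.

\bibitem{Ca87} D. Catlin, \emph{Subelliptic estimates for the $\dbar$-Neumann problem
on pseudoconvex domains}, Ann. of Math. 126 (1987).

\bibitem{CNS92} D.-C. Chang, A. Nagel and E. M. Stein, \emph{Estimates for the
$\dbar$-Neumann problem in pseudoconvex domains of finite type in $\C^2$}, Acta Math.
169 (1992).

\bibitem{Ch00} M. Christ, \emph{Hypoellipticity: geometrization and speculation}, in
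Complex Analysis and Geometry (Paris, 1997), Progr. Math. 188, Birkh\"auser, 2000.

\bibitem{Ch01a} M. Christ, \emph{Hypoellipticity in the infinitely degenerate regime},
in Complex Analysis and Geometry (Columbus, 1999), de Gruyter, 2001.

\bibitem{Ch01b} M. Christ, \emph{Spiraling and nonhypoellipticity for CR structures
degenerate along transverse real curves}, in Complex Analysis and Geometry (Columbus,
1999), de Gruyter, 2001.

\bibitem{Ch02} M. Christ, \emph{Hypoellipticity of the Kohn Laplacian for
three-dimensional tubular Cauchy-Riemann structures}, J. Inst. Math. Jussieu 1 (2002).

\bibitem{CF05} M. Christ and S. Fu, \emph{Compactness in the $\dbar$-Neumann problem,
magnetic Schr\"odinger operators, and the Aharonov-Bohm effect}, Adv. Math. 197 (2005).

\bibitem{DP81} K. Diederich and P. Pflug, \emph{Necessary conditions for
hypoellipticity of the $\dbar$-problem}, in Recent Developments in Several Complex
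Variables, Ann. of Math. Stud. 100, 1981.

\bibitem{FS02} S. Fu and E. Straube, \emph{Semi-classical analysis of Schr\"odinger
operators and compactness in the $\dbar$-Neumann problem}, J. Math. Anal. Appl. 271
(2002).

\bibitem{Ko72} J. J. Kohn, \emph{Boundary behavior of $\dbar$ on weakly pseudo-convex
manifolds of dimension two}, J. Differential Geom. 6 (1972).

\bibitem{Ko86} J. J. Kohn, \emph{The range of the tangential Cauchy-Riemann operator},
Duke Math. J. 53 (1986).

\bibitem{Ko00} J. J. Kohn, \emph{Hypoellipticity at points of infinite type}, Contemp.
Math. 251 (2000).

\bibitem{Ko02} J. J. Kohn, \emph{Superlogarithmic estimates on pseudoconvex domains and
CR manifolds}, Ann. of Math. 156 (2002).

\bibitem{Ku90} H. Kunita, \emph{Stochastic Flows and Stochastic Differential
Equations}, Cambridge University Press, 1990.

\bibitem{KS85} S. Kusuoka and D. Stroock, \emph{Applications of the Malliavin calculus,
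II}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 32 (1985).

\bibitem{LW99} A. Laptev and T. Weidl, \emph{Hardy inequalities for magnetic Dirichlet
forms}, Oper. Theory Adv. Appl. 108 (1999).

\bibitem{OT87} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic
functions}, Math. Z. 195 (1987).

\bibitem{Ra06} A. Raich, \emph{Heat equations in $\R\times\C$}, J. Funct. Anal. 240
(2006).

\bibitem{Si79} B. Simon, \emph{Functional Integration and Quantum Physics}, Academic
Press, 1979.

\bibitem{Ta96} M. Taylor, \emph{Partial Differential Equations II}, Springer, 1996.

\end{thebibliography}

\end{document}
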